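\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Law}{\operatorname{Law}}

\begin{document}
\title{Hausdorff dimension of sets of generic points\\ for homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
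\maketitle

\begin{abstract}
Let $\phi$ be a diagonalizable flow on a compact quotient $G/\Gamma$ of a simple Lie group, and let $U$ be its unstable subgroup. We prove that for every $\phi$-invariant measure $\mu$, ergodic or not,
$$\dim_H G_\mu(\phi)=\dim G-\dim U+\cL\big(h_\mu(\phi_1)\big),$$
where $G_\mu(\phi)$ is the set of generic points of $\mu$ and $\cL$ is the Lyapunov dimension function. This is the Hausdorff dimension form of Bowen's theorem on generic points, for flows which are in general not conformal. It applies to the geodesic flow of every closed locally symmetric manifold of negative curvature. The main step is a rigidity theorem for a single flow: every compactly supported ergodic measure with Zariski dense stable and unstable conditional measures has unstable dimension $\cL(h_\mu(\phi_1))$.
\end{abstract}

\section{Introduction}
In this paper a flow $(X,\phi)$ is a continuous action $(\phi_t)_{t\in\mathbb R}$ of the real line on a metric space $X$. We write $\mathcal M_\phi(X)$ for the set of $\phi$-invariant Borel probability measures and $h_\mu(\phi_1)$ for the entropy of the time one map. When $X$ is compact, the set of generic points of $\mu\in\mathcal M_\phi(X)$ is
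$$G_\mu(\phi)=\Big\{x\in X:\ \lim_{t\to\infty}\frac1t\int_0^tf(\phi_sx)\,ds=\int f\,d\mu\ \text{ for all }f\in C(X)\Big\}.$$

The problem of measuring such sets goes back to Eggleston \cite{Egg} and Billingsley \cite{Bi}, who computed the Hausdorff dimension of sets of numbers with prescribed digit frequencies. Bowen \cite{Bow} modelled his entropy of noncompact sets on Hausdorff dimension, and showed that the generic points of an ergodic measure of a continuous map have the entropy of that measure. Dou, Fan and Qiu \cite{Dou} defined a Bowen entropy $h^B_{top}$ for flows by means of reparametrization balls, and Wang, Chen, Wu and Lin obtained the corresponding theorem.

\begin{theorem}[\cite{WCWL}]\label{old}
If $\phi$ is a fixed-point free flow on a compact metric space and $\mu$ is ergodic, then $h^B_{top}(\phi,G_\mu(\phi))=h_\mu(\phi_1)$.
\end{theorem}

A change of speed along the orbits changes both sides of this identity, but it does not change the set of generic points. The Hausdorff dimension of that set is independent of the parametrization, and it is much harder to find. For hyperbolic systems which expand all unstable directions at the same rate, one passes from entropy to dimension by dividing by the Lyapunov exponent; see \cite{Man} for surface maps and \cite{BS,PeS} for conformal flows. If there are several rates, the Ledrappier--Young formula \cite{LY} involves the share of the entropy carried by each rate, and the general theory does not determine these shares. Results on generic points and level sets of averages without conformality have mostly concerned self-affine sets \cite{BF,BJKR,BM}. This leads to the following question: can the Hausdorff dimension of $G_\mu(\phi)$ be computed for the classical non-conformal flows, such as the geodesic flow of a complex hyperbolic manifold or a diagonal flow on a quotient of $SL_3(\mathbb R)$?

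We answer this question. Let $G$ be a connected simple Lie group with trivial centre, $\Gamma$ a discrete subgroup, and $X=G/\Gamma$. Let $\phi_t(x)=a_tx$, where $(a_t)$ is a nontrivial one-parameter subgroup such that $\Ad(a_t)$ is diagonalizable over $\mathbb R$. Write $\fg=\bigoplus_\chi\fg_\chi$, where $\Ad(a_t)=e^{t\chi}$ on $\fg_\chi$. Let $U$ and $U^-$ be the connected subgroups with Lie algebras $\fu=\bigoplus_{\chi>0}\fg_\chi$ and $\fu^-=\bigoplus_{\chi<0}\fg_\chi$. Their orbits are the unstable and stable manifolds. Put $\kappa=\dim U$, list the positive exponents with multiplicity as $\chi_1\le\dots\le\chi_\kappa$, and let $\Lambda_k=\chi_1+\dots+\chi_k$. For $0\le h\le\Lambda_\kappa$ define
\begin{equation}\label{L}
\cL(h)=\min_{0\le k<\kappa}\Big\{k+\frac{h-\Lambda_k}{\chi_{k+1}}\Big\}
=\sum_{i=1}^\kappa\Big(\frac1{\chi_i}-\frac1{\chi_{i+1}}\Big)\min\{h,\Lambda_i\},
\end{equation}
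where $1/\chi_{\kappa+1}=0$. This is the piecewise linear function with $\cL(\Lambda_k)=k$, the Lyapunov dimension in the spirit of Kaplan and Yorke \cite{KY}.

An invariant measure $\mu$ has leafwise measures $\mu_x^U$ on $U$, which describe its conditional measures on the orbits $Ux$; see \cite{EL}. We call $\mu$ \emph{Zariski dense} if, for almost every $x$, the supports of $\mu_x^U$ and $\mu_x^{U^-}$ are Zariski dense in $U$ and $U^-$. Let $B_r$ be the ball of radius $r$ about the identity in $U$. Our main results are the following.

\begin{theorem}\label{measure}
Let $\mu$ be a compactly supported probability measure on $X$ which is invariant and ergodic for $\phi$ or for $\phi_1$. If $\mu$ is Zariski dense, then
$$\lim_{r\to0}\frac{\log\mu_x^U(B_r)}{\log r}=\cL\big(h_\mu(\phi_1)\big)\quad\text{for $\mu$-a.e. }x.$$
Zariski density holds automatically if $h_\mu(\phi_1)>\Lambda_\kappa-\chi_1$.
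\end{theorem}

\begin{theorem}\label{generic}
Suppose that $X$ is compact. For every $\mu\in\mathcal M_\phi(X)$,
$$\dim_HG_\mu(\phi)=\dim G-\kappa+\cL\big(h_\mu(\phi_1)\big).$$
Moreover, $\dim_H\{u\in U:ux\in G_\mu(\phi)\}=\cL(h_\mu(\phi_1))$ for every $x\in X$.
\end{theorem}

In the language of \cite{LY}, Theorem \ref{measure} says that a fast direction carries no entropy unless all slower directions have full dimension. We do not assume that $\Gamma$ is arithmetic, that $\mu$ is a Gibbs measure, or that $\mu$ is invariant under a larger group. Theorem \ref{generic} has no hypothesis on $\mu$ at all. It gives the dimension spectrum of Birkhoff averages (Corollary \ref{birk}) and the following geometric statement.

\begin{theorem}\label{geod}
Let $\phi$ be the geodesic flow of a closed manifold of real dimension $n$, covered by a hyperbolic space over a division algebra of real dimension $q\in\{1,2,4,8\}$. Normalize the maximal sectional curvature to be $-1$. Then every invariant probability measure $\mu$ satisfies
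$$\dim_HG_\mu(\phi)=n+\min\Big\{h_\mu(\phi_1),\ \frac{h_\mu(\phi_1)+n-q}{2}\Big\}.$$
\end{theorem}

The conformal case $q=1$ is included only for completeness. Some density hypothesis is needed in Theorem \ref{measure}. Suppose that a closed complex hyperbolic surface contains a closed totally geodesic complex curve. The Liouville measure of the curve has entropy $2$ and unstable dimension $1$, whereas $\cL(2)=2$. The generic points of this ergodic measure therefore form a strictly larger set than the dimension of the measure suggests.

The plan of the proof of Theorem \ref{measure} comes from Hochman's work on self-similar measures \cite{Ho}. A loss of dimension produces entropy at very fine scales, and that entropy forces approximate translation invariance. This plan has been carried out for Furstenberg measures \cite{HSo,LPX}, for planar self-affine measures \cite{BHR}, and Li, Pan and Zhang \cite{LPZ} have recently treated self-affine measures with Zariski dense linear parts in all dimensions. Those works concern independent random products. Jordan and Rapaport \cite{JR} treated ergodic measures on self-similar sets in the line, and Dufloux \cite{Du} studied the dimension of complex hyperbolic limit sets through the Ledrappier--Young formula. The only independence available here is that the past of an orbit gives $o(n)$ information about its next $n$ steps. We use it directly, through the chain rule for mutual information and Pinsker's inequality, and we need no inverse theorem or projection theorem. Smoothing by noise is used as in \cite{BV}. Lemma \ref{noncon} is a quasi-decay estimate of the kind studied in \cite{DFSU}, and Lemma \ref{mass} is related to local entropy averages \cite{HSh}.

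Section \ref{two} collects notation and standard facts. In Section \ref{three} we compute the entropy of the unstable conditional measures in every quotient of $U$. Theorems \ref{measure} and \ref{generic} are proved in Sections \ref{four} and \ref{five}. Section \ref{six} treats geodesic flows and Birkhoff averages.

\section{Preliminaries}\label{two}
\subsection{The unstable group and its quotients}

Put $T=\phi_1$ and $\theta(g)=a_1ga_1^{-1}$. We identify $G$ with $\Ad(G)\subset SL(\fg)$, a closed semialgebraic set of matrices, and write $\|g\|$ for the operator norm. Let $P$ be the parabolic subgroup with Lie algebra $\bigoplus_{\chi\le0}\fg_\chi$. A \emph{quotient} will mean a group $Q=U/V$, where $V$ is a closed connected normal $\theta$-invariant subgroup of $U$. We write $\fq$ for its Lie algebra, $\bar u$ for the image of $u\in U$ in $Q$, and $\Lambda(Q)=\log\det(\theta|_\fq)$.

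Fix an inner product on $\fg$ for which the $\fg_\chi$ are orthogonal. It induces right-invariant Riemannian distances $d$ on $G$, $P$, $U$ and $Q$, and a distance on $X$. We put $|g|=d(g,1)$. The automorphism $\theta$ does not expand distances in $P$, and it expands distances in $U$ and $Q$ by a factor between $e^{\chi_1}$ and $e^{\chi_\kappa}$.

A polynomial on $G$ or $U$ is a polynomial in the matrix entries. Those of degree at most $D$ form a finite-dimensional space, invariant under $\theta$ and under left and right translations, on which we fix a norm. The logarithm $U\to\fu$ is polynomial, and so is the group law in exponential coordinates. By the structure of the big Bruhat cell \cite[\S14.21]{Bor}, multiplication maps $P\times U$ diffeomorphically onto an open dense set $PU=\{\Delta\ne0\}$, where $\Delta$ is a polynomial. Writing $\pi(pu)=u$, we may choose $\Delta$ so that $\Delta\cdot\log\pi$ extends to a polynomial map on $G$. For a quotient $Q$ put $\Pi(g)=\overline{\pi(g)}$. Then
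$$\Pi(pgu)=\Pi(g)\bar u\qquad(p\in P,\ g\in PU,\ u\in U).$$
Fix closed balls $\Omega\subset U$ and $\Omega_P\subset P$ about $1$, so small that $\Omega\Omega_P\subset PU$. The letter $C$ denotes constants which are independent of the time parameters.

\subsection{Unstable conditional measures}

Let $\mu$ be a compactly supported ergodic $T$-invariant probability measure, and put $h=h_\mu(T)$. We regard $x\in X$ as a random point with law $\mu$. Let $\cP$ be a finite Borel partition of a bounded neighbourhood of the support, with atoms of very small diameter. We require that $\cP$ be \emph{thin}, meaning that the $r$-neighbourhood of the boundaries of its atoms has measure $O(r)$. A partition generated by balls with generic radii has this property, even for countably many measures at once. Write $\cP_i^j=\bigvee_{l=i}^jT^{-l}\cP$.

Choose a point in each atom, and let $o(x)$ be the point chosen in the atom of $x$. There are unique small elements $g(x)\in G$, $u(x),Y(x)\in\Omega$ and $p(x)\in\Omega_P$ with
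\begin{equation}\label{coord}
x=g(x)o(x),\qquad g(x)=u(x)p(x),\qquad Y(x)=\pi(g(x)).
\end{equation}
Note that $u(x)=\pi(Y(x)p(x)^{-1})$. Let $\cF_n$ be the $\sigma$-algebra generated by $o(T^ix)$ and $p(T^ix)$ for $i\le n$, and let $\mu_x$ be the conditional law of $u(x)$ given $\cF_0$. Define $w_n(x)\in U$ by the first of the equivalent identities
\begin{equation}\label{w}
\theta^n(u(x))=u(T^nx)\,w_n(x),\qquad p(T^nx)o(T^nx)=w_n(x)\,T^n\big(p(x)o(x)\big).
\end{equation}
The second identity with $n=1$ shows that $p(Tx)$ and $w_1(x)$ are determined by $o(x)$, $p(x)$ and $o(Tx)$. Hence $\cF_n=\cF_0\vee\cP_1^n$, and $w_n$ is $\cF_n$-measurable.

The coordinate $Y$ is determined by the future:
\begin{equation}\label{future}
d(Y(x),Y(x'))\le Ce^{-l\chi_1}\quad\text{if $x,x'$ lie in one atom of }\cP_0^l.
\end{equation}
Indeed, $\theta^i(g(x')g(x)^{-1})$ is small for $0\le i\le l$, by induction on $i$. Also $Y(x')Y(x)^{-1}$ differs from $g(x')g(x)^{-1}$ by a small factor from $P$ on each side. So $\theta^l(Y(x')Y(x)^{-1})$ is bounded.

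We use the following standard facts from \cite{LY}; see \cite[\S9]{MT} and \cite[\S7]{EL} for homogeneous spaces.

\begin{theorem}\label{LY}
For almost every $x$, the $\cF_0$-atom of $x$ is a bounded neighbourhood of $x$ in $Ux$. The measure $\mu_x$, translated on the right by $u(x)^{-1}$, is the corresponding normalized restriction of $\mu_x^U$. Moreover $H(\cP_1^n|\cF_0)=nh$, and for every $r>0$,
$$\lim_{n\to\infty}-\frac1n\log\mu_x\{u:d(\theta^nu,\theta^nu(x))\le r\}=h\quad\text{a.e.}$$
\end{theorem}

We say that $\mu$ is \emph{$D$-dense along $U$} if, for almost every $x$, no nonzero polynomial of degree at most $D$ vanishes on the support of $\mu_x$. It is \emph{$D$-dense} if, in addition, the same holds with $T^{-1}$ and $U^-$ in place of $T$ and $U$. The positive exponents of $T^{-1}$ are again $\chi_1,\dots,\chi_\kappa$, so the two sides are symmetric.

\begin{lemma}\label{dense}
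\begin{enumerate}[1.]
\item If $\mu$ is not $D$-dense along $U$, then for almost every $x$ some nonzero polynomial of degree at most $D$ vanishes on the support of $\mu_x$.
\item The measure $\mu$ is Zariski dense if and only if it is $D$-dense for every $D$.
\item If $h>\Lambda_\kappa-\chi_1$, then $\mu$ is Zariski dense.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f$ vanishes on the support of $\mu_x$, then by \eqref{w} the polynomial $f(\theta^{-1}(u\,w_1(x)))$ almost surely vanishes on the support of $\mu_{Tx}$. Ergodicity gives (1).

In the situation of (1), the restriction of $\mu_x^U$ to the $\cF_{-n}$-atom of $x$ lies in a hypersurface of degree at most $D$ for every $n$. These atoms increase to $Ux$ by recurrence. Since the space of polynomials has finite dimension, one hypersurface serves for all $n$, and $\mu$ is not Zariski dense. The other implication in (2) is clear.

Suppose that $\mu_x$ lies in a hypersurface, and let $E$ be a subset of its support such that $\theta^n(E)$ is $1$-separated. The sets $\theta^{-n}(B_{1/3})u$, $u\in E$, are disjoint and have volume comparable to $e^{-n\Lambda_\kappa}$. They lie in the $e^{-n\chi_1}$-neighbourhood of a bounded part of the hypersurface, which has volume $O(e^{-n\chi_1})$. So $\#E=O(e^{n(\Lambda_\kappa-\chi_1)})$, and Theorem \ref{LY} gives $h\le\Lambda_\kappa-\chi_1$. This proves (3).
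\end{proof}

We also need density in the coordinate $Y$. Put
$$\omega_D(x)=\min\big\{\E\big(|R(Y)|\,\big|\,\cF_0\big)(x):\ \deg R\le D,\ \|R\|=1\big\}.$$
For fixed $p$, the maps $u\mapsto\pi(up)$ and $y\mapsto\pi(yp^{-1})$ are mutually inverse rational maps of bounded degree. Clearing denominators, we find for every $D$ an integer $D'$, depending only on $D$, $G$ and $a_1$, such that
\begin{equation}\label{omega}
\begin{aligned}
&\omega_D>0\ \text{ a.e.}&&\text{if $\mu$ is $D'$-dense along $U$},\\
&\omega_{D'}=0\ \text{ a.e.}&&\text{if $\mu$ is not $D$-dense along $U$}.
\end{aligned}
\end{equation}

\subsection{Entropy and noise}

We write $H$ for Shannon entropy, and also for differential entropy with respect to Haar measure when the variable has a density. Mutual information is denoted by $I$, and $\|\cdot\|$ applied to measures or densities is the $L^1$ norm. Pinsker's inequality bounds the $L^1$ distance of two probability measures by the square root of twice their relative entropy. In particular, for $\cB\subset\cA$,
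\begin{equation}\label{pinsker}
\E\|\Law(Z|\cA)-\Law(Z|\cB)\|\le\sqrt{2I(\cA;Z|\cB)}.
\end{equation}
If $(\cG_i)$ is a filtration and $E_i\in\cG_{i+1}$, then successive conditioning gives
\begin{equation}\label{super}
\E\prod_{i\le k}\frac{\mathbf 1_{E_i}}{\PP(E_i|\cG_i)}\le1\qquad(0/0=0).
\end{equation}

In each quotient $Q$ fix a maximal $1$-separated set, and let $[q]$ be a point of it nearest to $q$. A ball of bounded radius contains boundedly many such points, wherever its centre is. Therefore $H([q]\,|\,[q'])\le C$ whenever $d(q,q')$ is bounded. Also, multiplying $q$ on the right by a $\cB$-measurable element changes $H([q]\,|\,\cB)$ by at most $C$. We use these facts without comment.

Put $q_n=\theta^n(\bar u(x))$ and $H_n(Q)=H([q_n]\,|\,\cF_0)$. By \eqref{w},
\begin{equation}\label{cocycle}
q_{n+m}=(q_m\circ T^n)\,\theta^m(\bar w_n).
\end{equation}
Since $[q_{n+m}]$ determines $q_n$ and $\bar w_n$ up to bounded distance, we get
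$$H_{n+m}(Q)\ge H([\bar w_n]\,|\,\cF_0)+H([q_{n+m}]\,|\,\cF_n)-C\ge H_n(Q)+H_m(Q)-C.$$
Hence the limit
$$h(Q)=\lim_{n\to\infty}\frac1nH_n(Q)$$
exists. Comparing volumes gives $h(Q)\le\Lambda(Q)$. The bound $H_n(Q)\le H(\cP_1^n|\cF_0)+C$ gives $h(Q)\le h$. By Theorem \ref{LY} and Fatou's lemma, $h(U)=h$.

Let $\xi_0,\xi_1,\dots$ be independent elements of $Q$ with a common smooth compactly supported density, independent of $x$. Put
$$\zeta_j=\xi_j\,\theta^{-1}(\xi_{j+1})\,\theta^{-2}(\xi_{j+2})\cdots,\qquad\zeta=\zeta_0.$$
The $\zeta_j$ have a common smooth compactly supported density. For a random element $z$ of $Q$ which is independent of this noise, put $z^{(j)}=\zeta_j\theta^j(z)$. Then
\begin{equation}\label{markov}
z^{(j)}=\xi_j\,\theta^{-1}(z^{(j+1)}),
\end{equation}
so $z^{(j)}$ is obtained from $z^{(j+1)}$ by a Markov kernel. By right invariance, fixed $q,q'\in Q$ satisfy
\begin{equation}\label{lip}
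\|\Law(\zeta q)-\Law(\zeta q')\|\le Cd(q,q').
\end{equation}
If $q$ is bounded and random, and $\zeta$ is independent of $q$ and $\cB$ jointly, then
\begin{equation}\label{diff}
\big|H(\zeta q|\cB)-H([q]\,|\,\cB)\big|\le C.
\end{equation}
Indeed, $\zeta q$ determines $[q]$ up to boundedly many choices, and $H(\zeta q\,|\,[q],\cB)$ lies between $H(\zeta)$ and the logarithm of the volume of a fixed ball.

\section{An entropy formula for quotients of the unstable group}\label{three}

We keep the measure $\mu$ and the notation of Section \ref{two}. The aim of this section is the following formula.

\begin{theorem}\label{formula}
There is an integer $D$, depending only on $G$ and $a_1$, such that if $\mu$ is $D$-dense, then every quotient $Q$ satisfies
$$h(Q)=\min\{h,\Lambda(Q)\}.$$
\end{theorem}

The proof rests on an alternative concerning the centre $Z(Q)$, which we identify with a vector space. For a density $f$ on $Q$ and $c\in Z(Q)$, let $cf$ be the translate of $f$ by $c$. Let $f_{j,x}$ be the conditional density of $\zeta q_j$ given $\cF_0$, and define $\sigma_j$ by
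$$\sigma_j(T^jx,c)=\|f_{j,x}-cf_{j,x}\|.$$
The function $\sigma_j(\cdot,c)$ is $\cF_{-j}$-measurable. By \eqref{cocycle}, $f_{j+1,x}$ is the conditional expectation given $\cF_0$ of a right translate of $f_{j,Tx}$. Hence
$$\sigma_{j+1}(\cdot,c)\le\E\big(\sigma_j(\cdot,c)\,|\,\cF_{-j-1}\big).$$
This is a bounded reverse submartingale, so it converges almost surely. The functions $\sigma_j(x,\cdot)$ are symmetric and subadditive, and uniformly Lipschitz by \eqref{lip}. Thus, almost surely, they converge locally uniformly to a function $\sigma(x,\cdot)$, and
$$S(x)=\{c\in Z(Q):\sigma(x,c)=0\}$$
is a closed subgroup.

\begin{lemma}\label{alt}
Either $S(x)=\{1\}$ almost everywhere, or there is a $\theta$-invariant line $W\subset Z(Q)$ such that $W\subset S(x)$ almost everywhere.
\end{lemma}
\begin{proof}
By \eqref{markov} we have $\sigma_j(x,c)\le\sigma_{j+1}(Tx,\theta c)$, so $\theta^{-1}S(Tx)\subset S(x)$. By ergodicity, $S$ is almost everywhere trivial or almost everywhere nontrivial. In the second case put $r(x)=\inf\{|c|:c\in S(x),\ c\ne1\}$. Then $r(x)\le e^{-\chi_1}r(Tx)$, and recurrence gives $r=0$ almost everywhere. So the identity component $S^0(x)$ is a nonzero subspace.

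The dimension of $S^0$ is monotone along orbits, hence constant, and therefore $S^0(T^nx)=\theta^nS^0(x)$. Since $\theta$ is diagonalizable with positive eigenvalues, this sequence converges in the Grassmannian to a $\theta$-invariant subspace. By recurrence the limit is $S^0(x)$. By ergodicity $S^0$ is constant, and we let $W$ be an eigenline in it.
\end{proof}

Theorem \ref{formula} follows from the next two propositions.

\begin{prop}\label{sat}
Suppose that $W\subset S(x)$ almost everywhere, where $W$ is a line on which $\theta$ acts by $e^\chi$. Then $h(Q)\ge h(Q/W)+\chi$.
\end{prop}

\begin{prop}\label{unsat}
There is an integer $D$, depending only on $G$ and $a_1$, with the following property. If $\mu$ is $D$-dense, $Q\ne\{1\}$, and $S(x)=\{1\}$ almost everywhere, then $h(Q)=h$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{formula}]
Only the lower bound is needed. We use induction on $\dim Q$, the trivial quotient being clear. In the first case of Lemma \ref{alt}, Proposition \ref{unsat} applies. In the second case $Q/W$ is again a quotient, because $W$ is central, and
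$$h(Q)\ge\min\{h,\Lambda(Q)-\chi\}+\chi\ge\min\{h,\Lambda(Q)\}.$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sat}]
Fix $c\in W\setminus\{1\}$ and $L\in\mathbb N$. Let $\eta$ be uniformly distributed on $\{c^i:0\le i<e^{L\chi}\}$ and independent of everything else. For each $i$ we have $\sigma_j(T^jx,c^i)\to0$ in measure. As $\eta$ takes finitely many values,
$$H(\eta\zeta q_j|\cF_0)-H(\zeta q_j|\cF_0)=I(\eta;\eta\zeta q_j|\cF_0)\longrightarrow0.$$
By \eqref{diff} and centrality, $H_{j+L}(Q)\ge H([\eta q_{j+L}]\,|\,\cF_0)-C$ for large $j$.

The element $\theta^{-L}(\eta)$ is bounded independently of $L$. So $[\eta q_{j+L}]$ determines $\bar w_j$ up to bounded distance, and \eqref{cocycle} gives
$$H([\eta q_{j+L}]\,|\,\cF_0)\ge H_j(Q)+H([\eta q_L]\,|\,\cF_0)-C.$$
Next, $[\eta q_L]$ determines the image of $q_L$ in $Q/W$ up to bounded distance. Given $x$, it also determines $\eta$ up to boundedly many choices. By the chain rule,
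$$H([\eta q_L]\,|\,\cF_0)\ge H_L(Q/W)+L\chi-C.$$
Thus $H_{j+L}(Q)-H_j(Q)\ge H_L(Q/W)+L\chi-C$ for all large $j$. It follows that $Lh(Q)\ge H_L(Q/W)+L\chi-C$. Divide by $L$ and let $L\to\infty$.
\end{proof}

We need two lemmas for Proposition \ref{unsat}. Let $\mathcal R$ be the family of maps
$$\Phi:\Omega\to Q,\qquad\Phi(y)=\Pi(yp^{-1})\,q\qquad(p\in\Omega_P,\ q\in Q).$$
For $\Phi,\Phi'\in\mathcal R$ and $j\ge0$ consider the displacement $\delta(y)=\theta^j(\Phi'(y)\Phi(y)^{-1})$. Because the group law is polynomial,
\begin{equation}\label{rational}
\log\delta(y)=\frac{\mathbf R(y)}{\Delta(yp^{-1})^k\,\Delta(yp'^{-1})^k},
\end{equation}
where $\mathbf R:U\to\fq$ is a polynomial map of degree at most $D_0$. Here $k$ and $D_0$ depend only on $G$ and $a_1$. Fix a finite set $\Sigma\subset\Omega$ on which no nonzero polynomial of degree at most $D_0$ vanishes identically, and put
$$\rho_j(\Phi,\Phi')=\max_{y\in\Sigma}d\big(\theta^j\Phi(y),\theta^j\Phi'(y)\big).$$

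\begin{lemma}\label{disp}
For every $R_0$ there is $C$ such that the following hold whenever $\rho=\rho_j(\Phi,\Phi')\le R_0$.
\begin{enumerate}[1.]
\item The $C^1$ norm of $\log\delta$ on $\Omega$ is at most $C\rho$.
\item There is a polynomial $R$ with $\deg R\le D_0$ and $\|R\|=1$ such that $\rho|R(y)|\le C|\delta(y)|$ on $\Omega$.
\item For every $y\in\Omega$, the distance from $\delta(y)$ to $Z(Q)$ is at most $Ce^{-j\chi_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The denominator in \eqref{rational} is bounded away from zero on $\Omega$ and has bounded $C^1$ norm. By the choice of $\Sigma$, every norm of $\mathbf R$ is comparable to $\rho$. This gives (1). For (2), normalize a coordinate of $\mathbf R$ of largest norm.

For (3), fix $y$ and a unit vector $E\in\fg_\chi$ with $\chi>0$. Put $u=\pi(yp^{-1})$ and $y_t=\pi(\exp(tE)up)$. This curve passes through $y$ with bounded speed, and $\Phi(y_t)=\exp(t\bar E)\Phi(y)$. Writing $upp'^{-1}=p_1u_1$ with $p_1\in P$ and $u_1\in U$, we also have
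$$\Phi'(y_t)=\Pi\big(\exp(t\Ad(p_1^{-1})E)\big)\,\Phi'(y).$$
Let $E'$ be the $\fu$-component of $\Ad(p_1^{-1})E$. It involves only exponents at most $\chi$. Differentiating $\theta^j\Phi'=\delta\cdot\theta^j\Phi$ along the curve gives
$$\theta^j\bar E'=\dot\delta\,\delta^{-1}+e^{j\chi}\Ad(\delta)\bar E.$$
Take the components with exponents greater than $\chi$. The left side contributes nothing, the first term on the right is bounded by (1), and the last term contributes $e^{j\chi}(\Ad(\delta)\bar E-\bar E)$. Therefore $\|\Ad(\delta(y))-\mathrm{Id}\|\le Ce^{-j\chi_1}$ on $\fq$. The same bound follows for $\operatorname{ad}(\log\delta(y))$. The kernel of $\operatorname{ad}$ is the centre, so (3) holds.
\end{proof}

\begin{lemma}\label{noncon}
Suppose that $\mu$ is $D$-dense. There are $c_0>0$ and sets $X_n$ with $\mu(X_n)\to1$ such that, for all large $n$ and all nonzero polynomials $F$ on $G$ of degree at most $D$,
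$$\mu\{x\in X_n:|F(g(x))|\le e^{-n}\|F\|\}\le e^{-c_0n}.$$
\end{lemma}
\begin{proof}
For $E$ in a basis of $\fu$ or of $\fu^-$, put $\partial_EF(g)=\frac d{dt}F(\exp(tE)g)|_{t=0}$. The subalgebra generated by $\fu$ and $\fu^-$ is a nonzero ideal, so it equals $\fg$. Thus if $F$ and all its iterated derivatives of this kind vanish at one point, then $F=0$. By finite dimension and compactness there is $r_0$ such that, at every $g$ near $1$, some iterated derivative of order at most $r_0$ has modulus at least $\|F\|/C$.

Consequently, if $|F(g(x))|\le e^{-n}\|F\|$ and $n$ is large, there are an iterated derivative $F'$ of order less than $r_0$ and a vector $E$ with
$$|F'(g(x))|\le Ce^{-n/r_0}|\partial_EF'(g(x))|,\qquad\partial_EF'(g(x))\ne0.$$
There are boundedly many pairs $(F',E)$, so we may fix one. By symmetry assume $E\in\fu$. The polynomial $f(u)=F'(u\,p(x))$ on $U$ is $\cF_0$-measurable, and it remains to estimate the event
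\begin{equation}\label{tiny}
f\ne0,\qquad|f(u(x))|\le Ce^{-n/r_0}\|f\|.
\end{equation}

Put $f_j(u)=f(\theta^{-j}(u\,w_j(x)))$. This polynomial is $\cF_j$-measurable, and $f_j(u(T^jx))=f(u(x))$. Since $\|w_j\|$ grows at most exponentially, $\|f_j\|\ge e^{-c_1j}\|f\|$ for some $c_1$. By density and compactness there are $\eta>0$ and $A\in\cF_0$ with $\mu(A)>3/4$ such that
$$\mu_x\{|R|>2\eta\}\ge\eta\qquad(x\in A,\ \deg R\le D,\ \|R\|=1).$$
Choose $L$ so large that the $\cF_L$-measurable element $\hat u=\theta^{-L}(w_L)$ satisfies $|R(\hat u(x))-R(u(x))|\le\eta/2$ for all these $R$. The event
$$E_j=\{f\ne0,\ |f_j(\hat u(T^jx))|\le\eta\|f_j\|\}$$
belongs to $\cF_{j+L}$, and $\mu(E_j|\cF_j)\le1-\eta$ on $T^{-j}A$.

For a small $c_2>0$ and large $n$, \eqref{tiny} implies $E_j$ for all $0\le j<J=\lfloor c_2n\rfloor$. Let $X_n$ be the set where $T^jx\in A$ for at least half of these $j$, intersected with the analogous set for $T^{-1}$. The ergodic theorem gives $\mu(X_n)\to1$. On $X_n$, some residue class modulo $L$ contains at least $J/2L$ of these times. Applying \eqref{super} along each residue class, we find that the part of $X_n$ where \eqref{tiny} holds has measure at most $L(1-\eta)^{J/2L}$.
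\end{proof}

\begin{proof}[Proof of Proposition \ref{unsat}]
For $\gamma\in G$ let $F_\gamma$ be the polynomial on $G$ given by
$$F_\gamma(g)=\big|(\Delta\cdot\log\Pi)(g\gamma g^{-1})\big|^2.$$
Its degree is bounded independently of $\gamma$ and $Q$. We take $D$ larger than this bound, and so large that $\omega_{D_0}>0$ almost everywhere by \eqref{omega}.

Let $K$ be a large integer, to be fixed in Claim 2. We let $n\to\infty$ and put $m=Kn$. Write $w=w_n(T^{-n}x)$ and $Y=Y(x)$, and define
$$\Phi(y)=\Pi(y\,p(x)^{-1})\,\bar w,\qquad z=\Phi(Y)=q_n\circ T^{-n}.$$
So $\Phi$ is an $\cF_0$-measurable element of $\mathcal R$. We observe $\Phi$ with increasing precision. Let $\zeta_{y,j}$, for $y\in\Sigma$ and $j\ge0$, be new independent copies of $\zeta$. Put $\Phi_{y,j}=\zeta_{y,j}\theta^j\Phi(y)$ and
$$\cC_j=\cF_{-n}\vee\cP\vee\sigma(\Phi_{y,i}:y\in\Sigma,\ i\le j).$$
There is a constant $R_0$ such that two samples from the conditional law of $\Phi$ given $\cC_j$ almost surely have $\rho_j$-distance at most $R_0$.

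\medskip
\noindent{\bf Claim 1.} For every $K$ we have $I(x;\cC_m|\cC_0)=o(n)$.

\medskip
\noindent{\bf Claim 2.} If $K$ is large enough, then $H([w]\,|\,\cC_m)=o(n)$, where $[w]$ is taken in $U$.

\medskip
The claims are proved below. Each $\Phi_{y,0}$ is within bounded distance of $z$. So $I(x;\cC_0|\cF_{-n},[z])\le C$, and hence $I(x;\cC_0|\cF_{-n})\le H_n(Q)+C$. The claims now give
$$H_n(U)-C\le H([w]\,|\,\cF_{-n})\le I(x;\cC_m|\cF_{-n})+H([w]\,|\,\cC_m)\le H_n(Q)+o(n).$$
Thus $h=h(U)\le h(Q)$, as required.
\end{proof}

\begin{proof}[Proof of Claim 1]
{\bf Step 1. Choice of scales.} Fix $L\in\mathbb N$, and put $\cF_i^*=\cF_i\vee\bigvee_j\cC_j$ for $i\ge0$. Since $\Phi$ is $\cF_0$-measurable, $x$ has the same conditional law given $\cF_i^*$ as given $\cF_i$. Let $l=K'n$, where $K'$ is an integer with $K'\chi_1>K\chi_\kappa$. By Theorem \ref{LY},
\begin{equation}\label{I1}
I(\cF_0^*;\cP_1^l|\cC_0)\le H(\cP_1^l)-lh=o(n).
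\end{equation}
The $\sigma$-algebra $\cC_0$ contains $\cF_{-n}$ and determines $z$ up to bounded distance. So \eqref{diff} gives $H(z^{(m)}|\cC_0)\le H_{n+m}(Q)-H_n(Q)+C$. By \eqref{cocycle}, $H(z^{(m)}|\cF_L^*)\ge H_{m-L}(Q)-C$. Hence
\begin{equation}\label{I2}
I(\cF_L^*;z^{(m)}|\cC_0)\le H_{n+m}(Q)-H_n(Q)-H_{m-L}(Q)+C=o(n).
\end{equation}

For $L\le j\le m$ define
\begin{gather*}
I_j^1=I(\cC_{j+L};\cP_1^l\,|\,\cC_j),\qquad I_j^2=I(\cC_{j+L};\cP_1^L,z^{(j)}\,|\,\cC_j),\\
I_j^3=I(\cF_L^*;z^{(j)}\,|\,z^{(j-L)},\cC_j\vee\cP_1^L).
\end{gather*}
The chain rule along residue classes modulo $L$, together with \eqref{I1}, gives $\sum_jI_j^1=o(n)$. By \eqref{markov}, replacing $z^{(j)}$ by $z^{(m)}$ can only increase $I_j^2$. So the chain rule and \eqref{I2} give $\sum_jI_j^2=o(n)$, since $H(\cP_1^L)$ does not depend on $n$. Finally,
$$I_j^3\le I(\cF_L^*;z^{(j)}|z^{(j-L)},\cC_0)=I(\cF_L^*;z^{(j)}|\cC_0)-I(\cF_L^*;z^{(j-L)}|\cC_0),$$
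so $\sum_jI_j^3=o(n)$ by \eqref{I2}. There are therefore $\epsilon_n\to0$ such that all but $o(n)$ of the integers $0\le j\le m$ satisfy
$$j\ge\sqrt n,\qquad I_j^1+I_j^2+I_j^3\le\epsilon_n.$$
Call these $j$ \emph{good}. Call a nonnegative quantity \emph{negligible} if its maximum over good $j$ tends to $0$ when we take first $\limsup_{n\to\infty}$ and then $L\to\infty$.

Let $\Phi'$ and $\Phi''$ have the conditional law of $\Phi$ given $\cC_j$. Given $\cC_j$, we take them independent of each other and of all previous variables. We shall show that $\E\rho_j(\Phi',\Phi'')$ is negligible.

\medskip
\noindent{\bf Step 2. Approximate invariance.} Let $b$ be the atom of $\cP_0^L$ containing $x$. For a $\sigma$-algebra $\cC$ and a fixed map $\Psi\in\mathcal R$, put
$$M^{\cC}=\Law\big(b,z^{(j)}\,|\,\cC\big),\qquad M^{\cC}_\Psi=\Law\big(b,\zeta_j\theta^j\Psi(Y)\,|\,\cC\big).$$
When a random map is substituted for $\Psi$, it is held fixed in forming the conditional law. We make three comparisons.

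First, $\E\|M^{\cC_j}-M^{\cC_{j+L}}\|\le(2I_j^2)^{1/2}$ by \eqref{pinsker}.

Second, by Lemma \ref{disp}(1) at time $j+L$, the $\sigma$-algebra $\cC_{j+L}$ determines $\theta^j\Phi$ up to a uniform error $Ce^{-L\chi_1}$. So \eqref{lip} gives $\|M^{\cC_{j+L}}-M_\Phi^{\cC_{j+L}}\|\le Ce^{-L\chi_1}$ almost surely.

Third, by \eqref{future} and the choice of $l$, the partition $\cP_0^l$ determines $\theta^j\Psi(Y)$ up to an error $o(1)$, uniformly in $\Psi$ and $j\le m$. So \eqref{lip} and \eqref{pinsker} give
$$\E\sup_\Psi\|M_\Psi^{\cC_{j+L}}-M_\Psi^{\cC_j}\|\le(2I_j^1)^{1/2}+o(1).$$

Together these show that $\E\|M^{\cC_j}-M_\Phi^{\cC_j}\|$ is negligible. This expectation does not change if $\Phi$ is replaced by $\Phi'$ or by $\Phi''$.

Put $\delta(y)=\theta^j(\Phi''(y)\Phi'(y)^{-1})$. By Lemma \ref{disp}(1),(3) and \eqref{future}, for each atom $b$ there is $c_b\in Z(Q)$, depending measurably on $\Phi'$ and $\Phi''$, such that
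\begin{equation}\label{cb}
|c_b|\le C,\qquad d(\delta(Y(x)),c_b)\le Ce^{-L\chi_1}\quad(x\in b).
\end{equation}
Since $c_b$ commutes with the noise, $M_{\Phi''}^{\cC_j}$ is within $Ce^{-L\chi_1}$ of the image of $M_{\Phi'}^{\cC_j}$ under $(b,q)\mapsto(b,c_bq)$. Thus $M^{\cC_j}$ is almost invariant under this map. To state this precisely, put $\cB=\cC_j\vee\cP_1^L$, let $f^\cB$ be the conditional density of $z^{(j)}$ given $\cB$, and let $c=c_b$ for the atom $b$ containing $x$. Then
\begin{equation}\label{invB}
\E\|f^\cB-cf^\cB\|\ \text{ is negligible.}
\end{equation}

\medskip
\noindent{\bf Step 3. Conditioning on the whole past.} Let $\cA=\cF_L^*\supset\cB$, and let $f^\cA$ be the conditional density of $z^{(j)}$ given $\cA$. Let $k(q,q')$ be the transition density from $z^{(j)}$ to $z^{(j-L)}$. Let $r(q')$ be the ratio of the conditional densities of $z^{(j-L)}$ given $\cA$ and given $\cB$, with $0/0=0$. Put
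$$s(q)=\int k(q,q')r(q')\,dq'.$$
The number $I_j^3$ is the expected relative entropy of $f^\cA(q)k(q,q')$ with respect to $f^\cB(q)k(q,q')r(q')$. Applying Pinsker's inequality and integrating out $q'$, we get
$$\E\|f^\cA-sf^\cB\|\le(2I_j^3)^{1/2}.$$

We have $\E(r(q')|\cB)\le1$, and hence $\E(s(q)|\cB)\le1$. Fix a central element $c'$ with $|c'|\le C$. Translating $z^{(j)}$ by $c'$ translates $z^{(j-L)}$ by $\theta^{-L}(c')$. Since $\xi_{j-L}$ has a smooth density,
$$\E\big(|s(q)-s(c'^{-1}q)|\,\big|\,\cB\big)\le\int|k(q,q')-k(c'^{-1}q,q')|\,dq'\le Ce^{-L\chi_1}.$$
It follows that
$$\E\big(\|sf^\cB-c'(sf^\cB)\|\,\big|\,\cB\big)\le\|f^\cB-c'f^\cB\|+Ce^{-L\chi_1}.$$
The random element $c$ is independent of $\cA$ given $\cB$, so we may substitute $c'=c$. With \eqref{invB}, this shows that $\E\|f^\cA-cf^\cA\|$ is negligible.

By \eqref{cocycle}, $f^\cA$ is a right translate of $f_{j-L,T^Lx}$. Therefore $\|f^\cA-cf^\cA\|=\sigma_{j-L}(T^jx,c)$. Since $j\ge\sqrt n$, the measure $\mu$ is invariant, and $\sigma_i\to\sigma$ locally uniformly almost surely, we conclude that $\E\sigma(T^jx,c)$ is negligible.

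\medskip
\noindent{\bf Step 4. Use of the hypotheses.} For each $\eta>0$, the minimum of $\sigma(T^jx,c')$ over $\eta\le|c'|\le C$ is almost surely positive, because $S=\{1\}$. Its law does not depend on $j$, $n$ or $L$. Hence $\PP(|c|\ge\eta)$ is negligible. By \eqref{cb}, $\E|\delta(Y)|$ is negligible.

Given $\cF_0^*$, $\Phi'$ and $\Phi''$, the law of $Y$ is its conditional law given $\cF_0$. Lemma \ref{disp}(2) therefore gives
$$\E\big(\rho_j(\Phi',\Phi'')\,\omega_{D_0}(x)\big)\le C\,\E|\delta(Y)|.$$
Here $\rho_j(\Phi',\Phi'')\le R_0$, and $\omega_{D_0}$ is a fixed, almost surely positive function. So $\E\rho_j(\Phi',\Phi'')$ is negligible. This quantity does not involve $L$, and all but $o(n)$ scales are good. Hence
\begin{equation}\label{sumrho}
\sum_{j<m}\E\rho_j(\Phi',\Phi'')=o(n).
\end{equation}

Finally,
$$I(x;\cC_{j+1}|\cC_j)\le\sum_{y\in\Sigma}\big(H(\Phi_{y,j+1}|\cC_j)-H(\zeta)\big).$$
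The conditional density of $\Phi_{y,j+1}$ given $\cC_j$ is bounded and has support of bounded volume. By \eqref{lip}, it is within $C\,\E(\rho_j(\Phi',\Phi'')|\cC_j)$ in $L^1$ of some right translate of the density of $\zeta$. On such densities, entropy is bounded and uniformly continuous in the $L^1$ norm. So \eqref{sumrho} and the chain rule prove the claim.
\end{proof}

\begin{proof}[Proof of Claim 2]
We first show that $F_\gamma\ne0$ if $\gamma\ne1$. Let $G_0$ be the set of $k\in G$ such that $\Pi(gk)=\Pi(g)$ whenever both sides are defined. Since $PU$ is open and dense, $G_0$ is a closed subgroup. It is proper because $G_0\cap U=V\ne U$. For $g=pu$ we have $\Pi(gk)\Pi(g)^{-1}=\Pi(uku^{-1})$. So if $F_\gamma=0$, then $G_0$ contains every conjugate of $\gamma$, and simplicity gives $\gamma=1$.

The function $t\mapsto\min\{\|F_\gamma\|:\gamma\in G,\ 2\le\|\gamma\|\le t\}$, computed with a Euclidean norm on polynomials, is thus positive and semialgebraic. By \cite[\S2.6]{BCR} it is at least $t^{-C}$ for large $t$. Also, a discrete subgroup of $G$ has at most $t^C$ elements of norm at most $t$, when $t$ is large.

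Let $x'$ be a conditionally independent copy of $x$ given $\cC_m$. Write $p,w,\Phi$ and $p',w',\Phi'$ for the data of $x$ and $x'$. The two points have the same $\cF_{-n}$-data and the same base point $o=o(x)$. By \eqref{w}, $w^{-1}po=w'^{-1}p'o$. Hence
$$\gamma=p'^{-1}w'w^{-1}p$$
lies in the stabilizer of $o$, which is one of finitely many discrete subgroups. We have $\|\gamma\|\le e^{Cn}$. There is a constant $R_1$ such that $\|\gamma\|\ge2$ whenever $d(w,w')>R_1$.

For $g=g(x)=u(x)p$ we have $g\gamma g^{-1}=gp'^{-1}w'w^{-1}u(x)^{-1}$, and so
$$\Pi(g\gamma g^{-1})=\Phi'(Y)\Phi(Y)^{-1}.$$
By Lemma \ref{disp}(1) at time $m$, this element is within $Ce^{-Kn\chi_1}$ of the identity. Thus, on the event $d(w,w')>R_1$, one of at most $e^{C_1n}$ fixed nonzero polynomials $F_\gamma$ satisfies
$$|F_\gamma(g(x))|\le e^{(C_1-2K\chi_1)n}\|F_\gamma\|.$$
Here $C_1$ does not depend on $K$. Choose $K$ with $c_0(2K\chi_1-C_1)>C_1$. Lemma \ref{noncon} and a union bound give $\PP(d(w,w')>R_1)\to0$. The variable $[w]$ takes at most $e^{Cn}$ values, so
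$$H([w]\,|\,\cC_m)=H([w]\,|\,\cC_m,x')\le H([w]\,|\,[w'])\le C+Cn\,\PP(d(w,w')>R_1)=o(n).$$
This proves the claim.
\end{proof}

\section{Proof of Theorem \ref{measure}}\label{four}

Let $E_1,\dots,E_\kappa$ be an orthonormal basis of $\fu$ with $E_i\in\fg_{\chi_i}$. The span of $E_{i+1},\dots,E_\kappa$ is an ideal. Let $Q_i$ be the corresponding quotient, and let $d_i(u,u')$ be the distance between the images of $u$ and $u'$ in $Q_i$. Then $\Lambda(Q_i)=\Lambda_i$ and
\begin{equation}\label{di}
d_i(\theta^ju,\theta^ju')\le e^{j\chi_i}d(u,u').
\end{equation}

Let $v$ be a random element of $U$ and $(\cG_j)$ a filtration, indexed by a set of nonnegative integers. Assume that the conditional law $\lambda_j$ of $v$ given $\cG_j$ is almost surely carried by a set whose image under $\theta^j$ has diameter at most $1$. For $j<j'$ put
$$\Psi_i(j,j')=-\log\lambda_j\{v':d_i(\theta^{j'}v',\theta^{j'}v)\le3\}.$$

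\begin{lemma}\label{mass}
Let $B\subset U$ be a ball of radius $e^{-t}$. Consider a fixed finite family of intervals $[j,j']$ with disjoint interiors, each carrying a label $i$ such that $j'\le t/\chi_i$. Let $S$ be the sum of the corresponding $\Psi_i(j,j')$. Then
$$\E\big(\mathbf 1_B(v)e^S\big)\le1.$$
The same holds if $S$ is the average of finitely many such sums.
\end{lemma}
\begin{proof}
To an interval $[j,j']$ associate the event $A=\{\lambda_{j'}(B)>0\}\in\cG_{j'}$. It contains $\{v\in B\}$ up to a null set. Let $v_*$ be the centre of $B$. By \eqref{di}, on $A$ we have $d_i(\theta^{j'}v,\theta^{j'}v_*)\le2$, and on $\{v\in B\}$ this distance is at most $1$. Therefore $\PP(A|\cG_j)\le e^{-\Psi_i(j,j')}$ on $\{v\in B\}$. Now apply \eqref{super}. The last assertion follows from the convexity of the exponential.
\end{proof}

For $N\in\mathbb N$ define
$$\psi_{i,N}(x)=-\frac1N\log\mu_x\{u:d_i(\theta^Nu,\theta^Nu(x))\le4\}.$$
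A ball of radius $4$ about $q\in Q_i$ contains the cell $\{q':[q']=[q]\}$. It is contained in a union of boundedly many neighbouring cells, and each cell has boundedly many neighbours. So the expected ratio of the mass of the ball to the mass of the cell lies between $1$ and $C$. By Jensen's inequality, $|N\int\psi_{i,N}\,d\mu-H_N(Q_i)|\le C$. If $\mu$ is $D$-dense, with $D$ as in Theorem \ref{formula}, it follows that
\begin{equation}\label{psi}
\lim_{N\to\infty}\int\psi_{i,N}\,d\mu=\min\{h,\Lambda_i\}.
\end{equation}

We also record a covering estimate. If $A\subset U$ and $\theta^n(A)$ has bounded diameter, then $A$ lies in a right translate of the exponential of a box with sides $Ce^{-n\chi_i}$. So for each $0\le k<\kappa$,
\begin{equation}\label{cover}
A\text{ is covered by }Ce^{n(k\chi_{k+1}-\Lambda_k)}\text{ balls of radius }e^{-n\chi_{k+1}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{measure}]
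If $\mu$ is ergodic for $\phi$, then it is ergodic for $\phi_\tau$ for all but countably many $\tau$. Rescaling time multiplies $h$ and all the $\chi_i$ by the same factor, so we may assume that $\mu$ is ergodic for $T$. The last assertion of the theorem is Lemma \ref{dense}(3). By Theorem \ref{LY}, it suffices to compute the local dimension of $\mu_x$ at $\mu_x$-almost every point, for typical $x$.

Let $\epsilon>0$. By Theorem \ref{LY}, $\mu_x$ is carried by countably many sets, each of which is covered, for all large $n$, by $e^{n(h+\epsilon)}$ sets as in \eqref{cover}. Each has upper box dimension at most $k+(h+\epsilon-\Lambda_k)/\chi_{k+1}$ for every $k$. Hence the upper local dimension is at most $\cL(h)$ almost everywhere.

For the lower bound let $v$ have law $\mu_x$, put $x'=v\,p(x)o(x)$, and let $\cG_j$ be generated by the $\cP_1^j$-atom of $x'$. By \eqref{w}, the hypothesis of Lemma \ref{mass} holds, and $\Psi_i(j,j+N)\ge N\psi_{i,N}(T^jx')$. Use the intervals $[j,j+N]\subset[t/\chi_{i+1},t/\chi_i]$, with label $i$ and with $j$ in a given residue class modulo $N$. Averaging over the classes, we get $\E(\mathbf 1_B(v)e^{S_t})\le1$ for every ball $B$ of radius $e^{-t}$, where
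$$S_t=\sum_{i=1}^\kappa\ \sum_{t/\chi_{i+1}\le j\le t/\chi_i-N}\psi_{i,N}(T^jx').$$
By the ergodic theorem, \eqref{psi} and \eqref{L}, if $N$ is large then $\lim S_t/t>\cL(h)-\epsilon$ almost surely. So $\mu_x$ is carried by countably many sets $A$ such that
$$\mu_x(A\cap B)\le e^{-t(\cL(h)-\epsilon)}$$
for all large $t$ and all balls $B$ of radius $e^{-t}$. By the density theorem, the lower local dimension is at least $\cL(h)-\epsilon$ almost everywhere. Let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{generic}}\label{five}

In this section $X$ is compact, and $m_X$ is its Haar probability measure. The upper bound will follow from Bowen's entropy estimate. For the lower bound we approximate $\mu$ by measures to which Theorem \ref{formula} applies, and then join their typical orbits inside one unstable leaf. The joining is the usual one for a mixing homogeneous system (compare \cite{GSW}), but we must keep track of the position in the leaf.

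\begin{lemma}\label{glue}
For every small $\eta>0$ there is an integer $M(\eta)$ with the following property. Let $x_0,o_1,o_2,\ldots\in X$, let $\eta_1\ge\eta_2\ge\dots$ be small positive numbers, and let $0=t_0<s_1\le t_1<s_2\le\dots$ be integers with $s_k-t_{k-1}\ge M(\eta_k)$. Then there is a bounded Borel map $(u_k)\mapsto v$ from $\Omega^{\mathbb N}$ to $U$ such that
\begin{equation}\label{glued}
\theta^{s_k}(v)=e_ku_kg_k\qquad(k\ge1).
\end{equation}
Here $g_k\in G$ depends only on $u_1,\dots,u_{k-1}$ and satisfies $g_kT^{s_k}x_0=o_k$, and $|\theta^j(e_k)|\le C\eta_k$ for $0\le j\le t_k-s_k$. In particular,
$$d\big(T^{s_k+j}(vx_0),T^j(u_ko_k)\big)\le C\eta_k\qquad(0\le j\le t_k-s_k).$$
\end{lemma}
\begin{proof}
The map $T$ is mixing for $m_X$ \cite{HM}. By compactness, for all large $n$ and all $x,o\in X$ there are $p_1\in P$, $b_1\in U$ and $g\in G$, as small as we please, with $T^n(p_1b_1x)=go$. Write $\theta^n(p_1)^{-1}g=b_2p$ with $b_2\in U$ and $p\in P$, and put $b=\theta^{-n}(b_2^{-1})b_1$. Then $T^n(bx)=po$. We choose $M(\eta)$ so that $e^{-\chi_1M(\eta)}\le\eta$ and so that, for $n\ge M(\eta)$, this can be done with $|b|,|p|\le\eta$. The choice of $b$ and $p$ can be made Borel.

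Put $v_0=1$. Given $v_{k-1}$, choose $b_k\in U$ and $p_k\in P$ of size at most $\eta_k$ with
$$T^{s_k-t_{k-1}}\big(b_kT^{t_{k-1}}(v_{k-1}x_0)\big)=p_ko_k.$$
Write $\pi(u_kp_k^{-1})=p_k'u_kp_k^{-1}$, where $p_k'\in P$ and $|p_k'|\le C\eta_k$. Put
$$v_k'=\theta^{-t_{k-1}}(b_k)v_{k-1},\qquad g_k=p_k^{-1}\theta^{s_k}(v_k'),\qquad v_k=\theta^{-s_k}\big(\pi(u_kp_k^{-1})\big)v_k'.$$
Then $g_kT^{s_k}x_0=o_k$ and $\theta^{s_k}(v_k)=p_k'u_kg_k$. Also $d(\theta^{t_{k-1}}v_k,\theta^{t_{k-1}}v_{k-1})\le C\eta_k$. Summing a geometric series, we see that $v_k$ converges to some $v$ with $d(\theta^{t_k}v,\theta^{t_k}v_k)\le C\eta_k$. Take $e_k=\theta^{s_k}(vv_k^{-1})p_k'$.
\end{proof}

Taking $u_k=1$ and $\eta_k$ constant shows that $T$ has the specification property, without periodicity. By the entropy density theorem of Pfister and Sullivan \cite[Theorem 2.1]{PfS}, every $T$-invariant $\mu$ is then a weak$^*$ limit of ergodic $T$-invariant measures $\nu_k$ with $\liminf h_{\nu_k}(T)\ge h_\mu(T)$.

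\begin{lemma}\label{approx}
For any given $D$, these measures $\nu_k$ can be chosen $D$-dense.
\end{lemma}
\begin{proof}
The proof of Lemma \ref{dense} shows that $D$-density is a property of the leafwise measures, independent of the partition. Since entropy is affine, a diagonal argument allows us to assume that $\mu\ge\epsilon m_X$ for some $\epsilon>0$. We show that every sequence $\nu_k$ as above is then eventually $D$-dense. Otherwise, by symmetry and passage to a subsequence, we may assume that no $\nu_k$ is $D$-dense along $U$.

Choose $\cP$ thin for $\mu$ and for all the $\nu_k$, and let $D'$ be as in \eqref{omega}. Fix $N$. By \eqref{future} there is a $\cP_0^N$-measurable function $\hat Y$ within $Ce^{-N\chi_1}$ of $Y$. For a measure $\nu$ put
$$J_n(\nu)=\sum_{A\in\cP_{-n}^0}\ \min_{\deg R\le D',\ \|R\|=1}\int_A|R(\hat Y)|\,d\nu.$$
For $\nu_k$ we have $\omega_{D'}=0$ almost everywhere. So \eqref{pinsker} and Theorem \ref{LY} give
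$$J_n(\nu_k)\le Ce^{-N\chi_1}+C\big(H_{\nu_k}(\cP_1^N|\cP_{-n}^0)-Nh_{\nu_k}(T)\big)^{1/2}.$$
The atoms of $\cP_{-n}^N$ have $\mu$-null boundaries, and $H_\mu(\cP_1^N|\cP_{-n}^0)\to Nh_\mu(T,\cP)\le Nh_\mu(T)$. Letting $k\to\infty$ and then $n\to\infty$, we obtain
$$\limsup_{n\to\infty}J_n(\mu)\le Ce^{-N\chi_1}.$$

On the other hand, $\cP_{-n}^0$ is $\cF_0$-measurable. So, with $\omega_{D'}$ now computed for $m_X$,
$$J_n(\mu)\ge\epsilon J_n(m_X)\ge\epsilon\Big(\int\omega_{D'}\,dm_X-Ce^{-N\chi_1}\Big).$$
The integral is positive, because the unstable conditional measures of $m_X$ are absolutely continuous. For large $N$ this is a contradiction.
\end{proof}

We write $h^B_{top}(T,Z)$ for the Bowen entropy of a set $Z$ under the map $T$.

\begin{lemma}\label{upper}
If $Z\subset X$ and $h^B_{top}(T,Z)\le h\le\Lambda_\kappa$, then $\dim_HZ\le\dim P+\cL(h)$, and $\dim_H\{u\in U:ux\in Z\}\le\cL(h)$ for every $x$.
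\end{lemma}
\begin{proof}
Let $s>h$. Cover $Z$ by Bowen balls of small radius and arbitrarily large lengths $n_j$ with $\sum e^{-sn_j}\le1$. On a small piece of an unstable leaf each ball cuts out a set as in \eqref{cover}. This gives the bound $k+(s-\Lambda_k)/\chi_{k+1}$ on the leaf. In $X$, a Bowen ball lies in the exponential image of a box with the same sides in $\fu$ and with $\dim P$ further sides of bounded length. The covering number is then multiplied by at most $Ce^{n_j\chi_{k+1}\dim P}$. Let $s\to h$ and minimize over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Put $h=h_\mu(T)$, and note that $\dim P=\dim G-\kappa$.

\medskip
\noindent{\bf The upper bound.} Let $x\in G_\mu(\phi)$, and let $\nu$ be a limit point of $\frac1n\sum_{j<n}\delta_{T^jx}$. Then $\int_0^1(\phi_t)_*\nu\,dt=\mu$. All the measures $(\phi_t)_*\nu$ have the same entropy, so $h_\nu(T)=h$. Bowen \cite[Theorem 2]{Bow} proved that the points having such a limit measure of entropy at most $h$ form a set of Bowen entropy at most $h$. Lemma \ref{upper} gives both upper bounds.

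\medskip
\noindent{\bf The construction.} Fix $x_0\in X$. Take $\nu_k\to\mu$ from Lemma \ref{approx}, with $D$ as in Theorem \ref{formula}, and a partition $\cP$ which is thin for all $\nu_k$. Passing to a subsequence, assume that $h_{\nu_k}(T)\to h'\ge h$. By \eqref{psi} there are integers $N_k$ such that the functions $\psi_i^k=\psi_{i,N_k}$, formed with $\nu_k$, satisfy
$$\int\psi_i^k\,d\nu_k\longrightarrow\min\{h',\Lambda_i\}\qquad(1\le i\le\kappa).$$
Choose decreasing numbers $\eta_k\to0$ with $\eta_k\le\epsilon_0e^{-N_k\chi_\kappa}$, where $\epsilon_0$ is a small constant.

For each $k$ pick a $\nu_k$-typical point $x$. Put $o_k=p(x)o(x)$, and let $u_k$ have law $(\nu_k)_x$. Take the $u_k$ independent, and put $x_k=u_ko_k$. By the ergodic theorem there are integers $n_k$ and an event $A$ with $\PP(A)>1/2$ on which the following holds for all $k$ and all $n\ge n_k$. The empirical measure of the first $n$ iterates of $x_k$ is within $1/k$ of $\nu_k$, in a fixed metric for the weak$^*$ topology, and the corresponding average of each $\psi_i^k$ is within $1/k$ of its integral.

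Put $s_k=t_{k-1}+M(\eta_k)$, and choose $t_k$ so that
\begin{equation}\label{fast}
t_k-s_k\ge k\big(s_k+M(\eta_{k+1})+n_k+n_{k+1}+N_k+N_{k+1}\big).
\end{equation}
Let $v$ be given by Lemma \ref{glue}. By \eqref{fast}, the gaps and the first $n_k$ steps of each stage are negligible in time averages. Since $\eta_k\to0$, on $A$ the point $vx_0$ is generic for $\mu$ under $T$. As $\mu$ is $\phi$-invariant, $vx_0\in G_\mu(\phi)$.

\medskip
\noindent{\bf The lower bound.} For $0\le j\le t_k-s_k$, let $\cG_{s_k+j}$ be generated by $u_1,\dots,u_{k-1}$ and the $\cP_1^j$-atom of $x_k$. Consider two outcomes in the same atom of $\cG_{s_k+j}$, and mark the second by primes. By \eqref{glued} and \eqref{w},
$$\theta^{s_k+j}(v'v^{-1})=\theta^j(e_k')\,\tilde u\,\theta^j(e_k)^{-1},\qquad\tilde u=u(T^jx_k')\,u(T^jx_k)^{-1}.$$
So the left side is within $C\eta_k$ of the small element $\tilde u$. In particular the hypothesis of Lemma \ref{mass} holds. After applying $\theta^{N_k}$, the two elements are still within distance $1$. Moreover, the conditional law of $u(T^jx_k)$ given $\cG_{s_k+j}$ is $(\nu_k)_{T^jx_k}$. Hence
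$$\Psi_i(s_k+j,s_k+j+N_k)\ge N_k\psi_i^k(T^jx_k)\qquad(0\le j\le t_k-s_k-N_k).$$

Put $\beta_i(j)=\psi_i^k(T^{j-s_k}x_k)$ if $s_k\le j\le t_k-N_k$ for some $k$, and $\beta_i(j)=0$ otherwise. These numbers are nonnegative, and \eqref{fast} gives
\begin{equation}\label{cesaro}
\frac1n\sum_{j<n}\beta_i(j)\longrightarrow\min\{h',\Lambda_i\}\quad\text{uniformly on }A.
\end{equation}
Apply Lemma \ref{mass} to the intervals
$$[j,j+N_k]\subset[s_k,t_k]\cap[t/\chi_{i+1},t/\chi_i],$$
with label $i$ and with $j$ in one residue class modulo $N_k$ for each $k$. Average over the choices of classes. We obtain $\E(\mathbf 1_B(v)e^{S_t})\le1$ for every ball $B$ of radius $e^{-t}$, where $S_t$ is the sum of $\beta_i(j)$ over all these intervals.

Since $N_k=o(s_k)$, \eqref{cesaro} and \eqref{L} give $S_t/t\to\cL(h')$ uniformly on $A$. Therefore
$$\PP(A\cap\{v\in B\})\le e^{-t(\cL(h')-o(1))}$$
uniformly in $B$. By the mass distribution principle,
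$$\dim_H\{u\in U:ux_0\in G_\mu(\phi)\}\ge\cL(h')\ge\cL(h).$$
This holds for every $x_0$. The map $(u,p)\mapsto upx_0$ is a local diffeomorphism from $U\times P$ to $X$. So the slicing inequality \cite[Theorem 7.7]{Mat} gives $\dim_HG_\mu(\phi)\ge\dim P+\cL(h)$.
\end{proof}

\section{Geodesic flows and Birkhoff averages}\label{six}

\begin{proof}[Proof of Theorem \ref{geod}]
Let $G$ be the identity component of the isometry group of the universal cover, and let $\Gamma$ be its intersection with the deck group. Then $X=G/\Gamma$ is a smooth bundle with compact fibres over the unit tangent bundle. The geodesic flow is the image of a diagonalizable flow on $X$. This flow does not expand along the fibres, so every invariant measure of its time one map has the same entropy as its image. The positive exponents are $1$, with multiplicity $n-q$, and $2$, with multiplicity $q-1$. Thus $\cL(h)=\min\{h,(h+n-q)/2\}$.

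Let $Z\subset X$ be the preimage of $G_\mu(\phi)$, and put $h=h_\mu(\phi_1)$. The set $Z$ contains the generic points of any invariant lift of $\mu$, so $\dim_HZ\ge\dim P+\cL(h)$ by Theorem \ref{generic}. As in the proof of that theorem, every limit of empirical measures of a point of $Z$ has entropy $h$. Bowen's estimate and Lemma \ref{upper} give the reverse inequality. The fibres have dimension $\dim P-n$, and so $\dim_HG_\mu(\phi)=n+\cL(h)$.
\end{proof}

\begin{corollary}\label{birk}
Suppose that $X=G/\Gamma$ is compact, and let $f:X\to\mathbb R^k$ be continuous. If $\alpha=\int f\,d\mu$ for some $\mu\in\mathcal M_\phi(X)$, then
$$\dim_H\Big\{x:\lim_{t\to\infty}\frac1t\int_0^tf(\phi_sx)\,ds=\alpha\Big\}=\dim G-\kappa+\cL(h_\alpha),$$
where $h_\alpha=\sup\{h_\mu(\phi_1):\mu\in\mathcal M_\phi(X),\ \int f\,d\mu=\alpha\}$.
\end{corollary}
\begin{proof}
The level set contains $G_\mu(\phi)$ whenever $\int f\,d\mu=\alpha$, so Theorem \ref{generic} gives the lower bound. Let $x$ be in the level set, and let $\nu$ be a limit of its empirical measures under $T$. The measure $\int_0^1(\phi_t)_*\nu\,dt$ is $\phi$-invariant, gives $f$ the mean $\alpha$, and has entropy $h_\nu(T)$. Hence $h_\nu(T)\le h_\alpha$. The upper bound follows from \cite[Theorem 2]{Bow} and Lemma \ref{upper}.
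\end{proof}

\end{document}
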